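\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{defn}{Definition}
\newtheorem*{rk}{Remark}

\newcommand{\f}[1][p]{\mathbb{F}_{#1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\SU}{\mathit{SU}}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\bL}{\boldsymbol{\Lambda}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{On simple fusion systems at large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We determine the simple fusion systems on nonabelian $p$-groups of rank~$r$,
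for all primes $p$ which are large compared with~$r$. Each one is induced by
a simple group of Lie type in characteristic~$p$, or else lies in one of three
families built from the polynomial representations of $\SL_2(q)$.
The proof starts from the $F$-module carried by a non-normal essential
subgroup. It does not use the classification of the finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
A $p$-local finite group consists of a saturated fusion system and an
associated centric linking system. Green, H\'ethelyi and
Lilienthal~\cite{GHL} were led to study $F$-modules by a conjecture of
Oliver~\cite{Oliver}, which implies that for odd~$p$ the linking system always
exists and is unique. Chermak~\cite{Chermak} has since proved existence and
uniqueness by another route. This leaves the question of which saturated
fusion systems there are.

At odd primes many simple fusion systems are \emph{exotic}, meaning that no
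finite group induces them. Explaining how they arise is one of the open
problems in~\cite[\S III.7]{AKO}. The classifications known to us concern
particular $p$-groups: those of rank two~\cite{DRV}, of sectional rank
three~\cite{Grazian3}, of maximal class~\cite{GP}, of small order~\cite{PS},
or with an abelian subgroup of index~$p$~\cite{COS}. Others assume that the
system is generated by the automizers of two essential subgroups~\cite{vB}.
We allow any $p$-group and any number of essential subgroups, and ask only
that $p$ be large compared with the rank. Three families of exotic systems
survive.

\begin{defn}
Let $q$ be a power of~$p$ and let $2\leq d<p$. Let $A$ be the additive group
of polynomials in $\f[q][\xi]$ of degree at most~$d$, let $X=\f[q]$ act on it
by $f(\xi)\mapsto f(\xi+x)$, and set $S=A\rtimes X$. Regarding $A$ as the
space of binary forms of degree~$d$ makes $S$ a Sylow subgroup of
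$A\rtimes\SL_2(q)$. Write $\mathcal G$ for the fusion system of this group.

For $e\in\{0,1\}$ let $E_e$ be generated by $X$ and the polynomials of degree
at most~$e$, so that $E_e/E_e'\cong\f[q]^2$. For $a\in\f[q]^\times$ define
$t_a\in\Aut(S)$ by $x\mapsto a^{-1}x$ and $f(\xi)\mapsto a^{1-e}f(a\xi)$.
The automorphisms of $E_e$ which commute with $t_{-1}$, centralize $E_e'$ and
act on $E_e/E_e'$ as elements of $\SL_2(q)$ form a copy of $\SL_2(q)$.
Let $\mathcal P_e$ be the fusion system generated by this group, the~$t_a$ and
$\Inn(S)$. The \emph{polynomial systems} are
\[
\mathcal P_0\,,\qquad \langle\mathcal P_0,\mathcal G\rangle\,,\qquad
\text{and, for $d\geq3$,}\quad \langle\mathcal P_1,\mathcal G\rangle\,.
\]
\end{defn}

\noindent
These systems are not new. Up to extensions of index prime to~$p$, the last
two families are due to Clelland and Parker~\cite{CP}. For all three,
including their saturation and exoticity, see \cite{COS} when $q=p$ and
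\cite{GPSvB} otherwise. Our main result is that there is nothing else.

\begin{theorem}
\label{thm:main}
For every $r$ there is a number $f(r)$ with the following property. Let
$p>f(r)$ be a prime, and let $\F$ be a saturated fusion system on a $p$-group
of rank at most~$r$, with $O_p(\F)=1$. Then $O^{p'}(\F)$ is a direct product
of polynomial systems and of fusion systems of finite simple groups of Lie
type in characteristic~$p$.
\end{theorem}

\begin{corollary}
\label{cor:main}
If $p>f(r)$, then every simple fusion system on a nonabelian $p$-group of rank
at most~$r$ is polynomial or of Lie type in characteristic~$p$. In particular
every exotic one is polynomial.
\end{corollary}

\begin{rk}
This is an analogue for fusion systems of the theorems of Nori~\cite{Nori} and
Larsen--Pink~\cite{LP} on finite linear groups. We apply the latter to
automizers, and we give no explicit value for $f(r)$.
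\end{rk}

\noindent
Recall that a faithful $\f G$-module $V$ is an \emph{$F$-module} if
$|B||C_V(B)|\geq|V|$ for some elementary abelian $p$-subgroup $B\neq1$ of~$G$.
In rank less than~$p$ Oliver's conjecture holds trivially, by
\cite[Lemma~2.2]{GHL}, and we prove nothing new about that conjecture.
But $F$-modules still govern the exotic behaviour. We shall see that every
non-normal essential subgroup carries the natural $F$-module for $\SL_2(q)$,
and that this one module determines a direct factor of the system.
Accordingly the proof has two parts. In both, $\F$ is a saturated fusion
system on a $p$-group $S$ of rank at most~$r$, the prime $p$ is large compared
with~$r$, and $O_p(\F)=1$, $O^{p'}(\F)=\F$.

\begin{theorem}
\label{thm:poly}
If $\F$ is not a nontrivial direct product and some essential subgroup is not
normal in~$S$, then $\F$ is a polynomial system.
\end{theorem}

\begin{theorem}
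\label{thm:Lie}
If every essential subgroup is normal in~$S$, then $\F$ is the fusion system
of a direct product of simple groups of Lie type in characteristic~$p$.
\end{theorem}

\noindent
For Theorem~\ref{thm:poly} we climb a tower of normalizers. This idea goes
back to H\'ethelyi's soft subgroups~\cite{Hethelyi}, and Grazian~\cite{Pearls}
used it for essential subgroups of order $p^2$ and~$p^3$.
For Theorem~\ref{thm:Lie} we follow Nori in passing to a Lie algebra.
\medskip

\paragraph{\emph{Structure of the paper}}
We collect facts about automizers in \S\ref{sect:auto}, and analyse a
non-normal essential subgroup in \S\ref{sect:tower}.
In \S\ref{sect:tori} we attach commuting tori to the essential subgroups.
These are used to prove Theorem~\ref{thm:poly} in \S\ref{sect:poly}, and
Theorems \ref{thm:Lie} and~\ref{thm:main} in \S\ref{sect:Lie}.
The example in \S\ref{sect:example} shows that $p$ has to grow with the rank.

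\section{Automizers at large primes}
\label{sect:auto}
\noindent
Our terminology is that of~\cite{AKO}. In particular, essential subgroups are
fully normalized. By a theorem of Thompson \cite[III.12.3]{Huppert}, for odd
$p$ every subgroup of a $p$-group of rank~$r$ is generated by $r(r+1)/2$
elements. So we may work with the sectional rank instead of the rank.

Until the end of \S\ref{sect:Lie}, $\F$ is a saturated fusion system on~$S$,
and every section of $S$ is generated by $r$ elements. \emph{Bounded} means
bounded in terms of~$r$, and $p$ is assumed to exceed finitely many bounded
quantities. We write $k$ for an algebraic closure of~$\f$.
We need two standard facts.
\begin{description}
\item[(F1)] An $\F$-automorphism which is the identity on an $\F$-centric
subgroup $P$ is conjugation by an element of $Z(P)$ \cite[Prop.~A.8]{BLO}.
\item[(F2)] If $P$ is $\F$-centric and fully normalized, then $N_\F(P)$ has a
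\emph{model}: it is the fusion system of a finite group $G$ with Sylow
subgroup $N_S(P)$, such that $P\trianglelefteq G$ and $C_G(P)\leq P$
\cite[III.5.10]{AKO}.
\end{description}

\begin{lemma}
\label{lemma:LP}
Let $G\leq\GL_r(p)$ with $O_p(G)=1$. Then $O^{p'}(G)$ is a central product of
quasisimple groups of Lie type in characteristic~$p$. If $G$ is a $p'$-group,
then it has an abelian normal subgroup of bounded index.
\end{lemma}

\begin{proof}
By \cite[Theorem~0.2]{LP} there are normal subgroups $G_2\leq G_1$ of~$G$,
where $|G:G_1|$ is bounded, $G_1/G_2$ is a direct product of simple groups of
Lie type in characteristic~$p$, and $G_2$ is an abelian $p'$-group. As $p$ is
large, $O^{p'}(G)\leq G_1$. A $p$-element fixes each of the at most $r$
eigenspaces of $G_2$ on~$k^r$, so it centralizes~$G_2$. The lemma follows.
\end{proof}

\noindent
For $P\leq S$ the lemma applies to $\Aut_\F(P)/O_p(\Aut_\F(P))$, which acts
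faithfully on the sum of the composition factors of $P/\Phi(P)$.
For an essential subgroup $D$ we set
\[
L_D=O^{p'}(\Aut_\F(D))\,,\qquad M_D=O^p(L_D)\,.
\]
The group $L_D/\Inn(D)$ has a strongly $p$-embedded subgroup, so it has Lie
rank one. Hence it is a central quotient of $\Lambda=\SL_2(q)$ or $\SU_3(q)$,
for some power $q$ of~$p$.

\begin{lemma}
\label{lemma:rank1}
Let $D$ be essential.
\begin{enumerate}
\item A normal subgroup of $L_D$ which contains conjugation by an element of
$N_S(D)\setminus D$ contains $M_D$.
\item If a $p'$-subgroup $\Theta\leq\Aut_\F(S)$ normalizes $D$ and centralizes
$N_S(D)/D$, then $\Theta$ centralizes $L_D/\Inn(D)$, and
$L_D=\Inn(D)\,C_{L_D}(\Theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part holds because $L_D/\Inn(D)$ is quasisimple with centre of order
prime to~$p$. An automorphism of this group which has order prime to~$p$ and
centralizes a Sylow $p$-subgroup is trivial, by \cite[2.5.1]{GLS}. Coprime
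action now gives the second part.
\end{proof}

\noindent
Write $\Lambda=\bL(\f)$, where $\bL$ is obtained by restriction of scalars.
Over $k$ it is a product of copies of $\SL_2$ or $\SL_3$. Frobenius permutes
its simple roots cyclically. If there are $M$ of them and $U$ is the standard
Sylow subgroup of~$\Lambda$, then $|U/\Phi(U)|=p^M$, so $M\leq r$.
The standard torus of $\Lambda$ is $\f[p^M]^\times$, and it is irreducible on
$U/\Phi(U)$. A weight which takes the values $c_0,\ldots,c_{M-1}$ on the simple
coroots restricts to the character $a\mapsto a^{\sum c_sp^s}$.

Call a character of this form \emph{small} if the $c_s$ are bounded.
A small character determines its coefficients, because
\begin{equation}
\label{eqn:small}
\sum_s c_sp^s\equiv0 \pmod{p^M-1}\quad\text{and}\quad\sum_s|c_s|<p-1
\quad\text{imply}\quad c_s=0\ \text{for all } s\,.
\end{equation}
Let $h$ be the inclusion of $\f^\times$ in the torus. A small character has the
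integer \emph{$h$-weight} $\sum c_s$. The $h$-weights on $U$ are positive.

\begin{lemma}
\label{lemma:modules}
Let $W$ be an $\f\Lambda$-module of bounded dimension. Then $W$ is semisimple,
and $W\otimes k$ is the restriction of a direct sum of simple $\bL$-modules
with bounded highest weights. A unipotent element $\exp x$ acts as the
exponential of the action of~$x$. After extending scalars, $C_W(U)$ and
$W/[W,U]$ are the sums of the highest and of the lowest weight spaces of the
summands.
\end{lemma}

\begin{proof}
Modules of dimension at most $p-2$ are semisimple~\cite{Jantzen}. By
Steinberg's theorem the simple modules come from restricted highest weights.
Such a weight is bounded, since its value on a simple coroot is less than the
dimension. Hence the divided powers of degree at least $p$ act as zero, which
gives the assertion on exponentials. The last assertion is standard; see
\cite[\S2.8]{GLS}.
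\end{proof}

\section{$F$-modules and normalizer towers}
\label{sect:tower}
\noindent
We need the following case of the Local $C(G,T)$ Theorem
\cite[Theorem~1.5 and Corollary~1.6]{BHS}, which for $\SL_2(q)$ goes back to
Baumann and Niles. Its hypothesis forces the Thompson subgroup to produce an
$F$-module.

\begin{theorem}
\label{thm:CGT}
Let $p\geq5$, and let $L$ be a finite group with $C_L(O_p(L))\leq O_p(L)$ such
that $L/O_p(L)$ is a central quotient of $\SL_2(q)$ or $\SU_3(q)$. Suppose that
no nontrivial characteristic subgroup of a Sylow $p$-subgroup is normal
in~$L$. Then $L/O_p(L)\cong\SL_2(q)$, and $[O_p(L),O^p(L)]$ is a natural
module for this group.
\end{theorem}

\begin{proposition}
\label{prop:block}
Let $E$ be essential and not normal in~$S$. Let $L=O^{p'}(G)$ for a model $G$
of $N_\F(E)$, and set $V=[E,O^p(L)]$. Then $O^p(L)=V\Lambda$ with
$\Lambda\cong\SL_2(q)$. Moreover $V'\leq Z(V)$, the module $V/V'$ is natural,
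and $E=VQ$ with $Q=C_E(O^p(L))$ and $V\cap Q=V'$.
\end{proposition}

\begin{proof}
Set $N=N_S(E)$ and $N_2=N_S(N)>N$. Let $K$ be the largest subgroup of $E$
normalized by both $L_E$ and~$N_2$. We claim that $M_E$ centralizes~$K$.
To prove this we may apply a morphism defined on $N_S(K)$ and so assume that
$K$ is fully normalized. We keep the notation $N_2$ for the image of this
group. The image of $E$ is still essential, as its normalizer is no smaller.

Suppose that $C_S(K)\leq E$. Then $L_E$ and $N_2$ normalize $C_S(K)$, so
$C_S(K)\leq K$ and $N_\F(K)$ has a model~$G_K$. The group $N_{G_K}(E)/E$ lies
between $L_E/\Inn(E)$ and $\Out_\F(E)$, so $E$ is a radical $p$-subgroup
of~$G_K$. By Lemma~\ref{lemma:LP} and the Borel--Tits theorem
\cite[3.1.5]{GLS}, its normalizer contains a Sylow subgroup of~$G_K$.
As $E$ is fully normalized, it is normal in $N_S(K)\geq N_2$, a contradiction.
So $C_S(K)\nleq E$, and some element of $N\setminus E$ centralizes~$K$.
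The claim follows by Lemma~\ref{lemma:rank1}.

By the claim, a $p'$-element of $L$ which centralizes $E/K$ centralizes~$E$.
So $E/K$ contains its centralizer in $L/K$. By the choice of~$K$, no nontrivial
characteristic subgroup of $N/K$ is normal in $L/K$. Thus
Theorem~\ref{thm:CGT} shows that $L/E\cong\SL_2(q)$ and that $V/C$ is natural,
where $C=V\cap K$ is central in $O^p(L)$.

Let $\iota\in L$ be an involution, and set $Q=C_E(\iota)$ and
$\Lambda=O^p(C_L(\iota))$. Then $E=VQ$, $V\cap Q=C$ and $L=VC_L(\iota)$.
The group $\Lambda$ centralizes $Q/C$ and~$C$, and hence~$Q$. So it is a
perfect central extension of $\SL_2(q)$, and $\Lambda\cong\SL_2(q)$.
It follows that $O^p(L)=V\Lambda$. Since $V=[V,O^p(L)]$, splitting $V/V'$
under $\iota$ gives $C=V'$. Finally each $g\in Q$ defines a homomorphism
$v\mapsto[v,g]$ from $V/C$ to~$C$. This commutes with~$\iota$, so it is trivial.
\end{proof}

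\noindent
Let $T=\f[q]^\times$. For $j\neq0$, the \emph{module of weight~$j$} is $\f[q]$
with $a\in T$ acting as~$a^j$. Trivial modules have weight~$0$.
By~\eqref{eqn:small}, the modules of bounded nonzero weight are simple and
pairwise non-isomorphic.

\begin{lemma}
\label{lemma:weights}
Let $T$ act on a $p$-group $P$ so that every composition factor is a module of
some bounded weight.
\begin{enumerate}
\item Let $U_1,U_2$ be invariant subgroups whose composition factors have
weights $i$ and $j$ respectively. Then all composition factors of
$[U_1,U_2]/[U_1,U_2,\langle U_1,U_2\rangle]$ have weight $i+j$. In particular
$U_1$ and $U_2$ commute if this weight does not occur in $[U_1,U_2]$.
\item Suppose that the weight $j\neq0$ occurs exactly once in $P$, and that
$2j$ does not occur. Then $P$ has a unique invariant subgroup of order $q$ and
weight~$j$. It lies in every invariant subgroup in which the weight $j$ occurs.
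\end{enumerate}
\end{lemma}

\begin{proof}
The group in (1) is a quotient of $U_1/U_1'\otimes U_2/U_2'$. Its characters
have exponents $ip^s+jp^t$. For $i,j\neq0$, \eqref{eqn:small} shows that such
an exponent is congruent to $lp^u$ with $l$ bounded only if $s=t$ and $l=i+j$.

For (2), let $U$ be minimal among the invariant subgroups in which the weight
$j$ occurs. Then $U/\Phi(U)$ is the module of weight~$j$. The next factor of
the lower $p$-central series of $U$ can only involve the weights $j$ and~$2j$,
so $\Phi(U)=1$. Two such subgroups commute by~(1), and so they are equal.
\end{proof}

\begin{defn}
A \emph{tower of height $n\geq1$} is a subgroup $P=XAQ$ of $S$ with an action
of~$T$, such that:
\begin{itemize}
\item $A$ is the group of polynomials in $\f[q][\xi]$ of degree at most~$n$,
modulo some additive subgroup of the constants; and $XA=A\rtimes X$, where
$X=\f[q]$ acts by translation;
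\item $Q$ centralizes $XA$, and meets it in the image $C$ of the constants;
\item $a\in T$ centralizes~$Q$, multiplies $X$ by $a^{-1}$, and sends $f(\xi)$
to $f(a\xi)$.
\end{itemize}
We write $Y_j=\f[q]\xi^j$ and $P_j=XY_1\cdots Y_jQ$. Note that $n\leq r$.
\end{defn}

\begin{lemma}
\label{lemma:extend}
Let $P\trianglelefteq P^*\leq S$, where $P$ is a tower of height $n$ and
$C_S(P)\leq P$. Suppose that the action of $T$ extends to~$P^*$, and that
$P^*/P$ is the module of weight $n+1$. Then $P^*$ is a tower of height $n+1$,
with $P^*_n=P$.
\end{lemma}

\begin{proof}
Lemma~\ref{lemma:weights} provides a subgroup $Y_{n+1}$ of weight $n+1$, and
shows that it centralizes $Q$ and~$A$. So it does not centralize~$X$. By the
same lemma $[X,Y_{n+1}]$ is the normal closure of $Y_n$ in
$\langle X,Y_{n+1}\rangle$, which lies in~$A$. Hence $A^*=AY_{n+1}$ is
elementary abelian and normalized by~$X$.

Let $\delta(x)$ be the logarithm of the action of $x\in X$ on~$A^*$. Since
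$A^*$ has rank less than~$p$, the map $\delta$ is additive. It is also
$T$-equivariant. By~\eqref{eqn:small}, the map $(x,y)\mapsto\delta(x)y$ on
$X\times Y_{n+1}$ takes its values in $Y_n$ and is a nonzero multiple of the
field multiplication. After rescaling $Y_{n+1}$ we have
$\delta(x)=x\,d/d\xi$, as required.
\end{proof}

\begin{lemma}
\label{lemma:step}
Let $P$ be a fully normalized tower of height $n\geq2$ on which $T$ acts by
$\F$-automorphisms. Suppose that $P_1$ is essential and $N_S(P_1)=P_2$.
Then $\Aut_S(P)$ is normal in $\Aut_\F(P)$. If $P\neq S$, then $N_S(P)/P$ is
the module of weight $n+1$.
\end{lemma}

\begin{proof}
Set $\tilde P=P$ if $C=1$, and $\tilde P=P/Z(P)$ otherwise. In both cases
$\tilde P=R\times\tilde Q$ with $R=XA/C$. For $1\neq x\in X$ we have
$C_{\tilde P}(x)=\tilde P_1$, and the conjugacy class of $x$ is~$xR'$.
The group $R$ is directly indecomposable: one factor in a decomposition
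contains an element $g$ outside $A/C$, and then $[g,R]=R'\geq Z(R)$.

By the Krull--Schmidt theorem \cite[\S I.12]{Huppert}, $\Aut(\tilde P)$
permutes the subgroups $R_iZ(\tilde P)$, where the $R_i$ are the nonabelian
indecomposable factors of~$\tilde P$. There are at most $r$ of these. So
$\mathcal A=O^{p'}(\Aut_\F(P))$ fixes each of them, and acts on
\[
W=RZ(\tilde P)/R'Z(\tilde P)\cong X\oplus Y_n\,.
\]
The commutator map from $W\times W$ to $R'/[R',R]$ is a multiple of the
determinant on $\f[q]^2$. So $\mathcal A$ permutes the $\f[q]$-lines of~$W$,
and acts semilinearly. As it is generated by $p$-elements and $q\leq p^r$, we
obtain a homomorphism $\rho\colon\mathcal A\to\SL_2(q)$.

We claim that a $p$-element $\alpha\in\mathcal A$ which fixes the line $X$ is
inner. Indeed $x^\alpha\in xR'Z(\tilde P)$, so $\alpha$ maps $P_1$ to a
$P$-conjugate. We may therefore assume that $\alpha$ normalizes~$P_1$.
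Choose $\gamma\in\Aut_\F(P)$ such that $\alpha^\gamma$ is conjugation by some
$g\in N_S(P)$. Then $g$ normalizes $P_1^\gamma$. Since $P_1$ is fully
normalized, $N_S(P_1^\gamma)=P_2^\gamma\leq P$. So $g\in P$, proving the claim.

Thus no nontrivial unipotent element of $\rho(\mathcal A)$ fixes~$X$. Suppose
that one of them fixes a line other than~$Y_n$. Conjugating by~$T$, we find at
least $(q-1)/(n+1)$ Sylow $p$-subgroups in $\rho(\mathcal A)$. By Dickson's
list of subgroups \cite[II.8.27]{Huppert} this forces
$\rho(\mathcal A)=\SL_2(q)$, a contradiction. So $\rho(\mathcal A)$ lies in the
unipotent group $\Hom_{\f[q]}(X,Y_n)$, which is the module of weight $n+1$.

By the claim, $\ker\rho/\Inn(P)$ is a $p'$-group. So $\mathcal A$ has no
composition factor of Lie type in characteristic~$p$, and by
Lemma~\ref{lemma:LP} it is a $p$-group. Hence $\mathcal A=\Aut_S(P)$, and
$N_S(P)/P\cong\rho(\mathcal A)$ is a submodule of a simple $T$-module.
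\end{proof}

\begin{proposition}
\label{prop:tower}
Let $E$ be essential and not normal in~$S$. After replacing $E$ by an
essential $\F$-conjugate, $S$ is a tower of height $n\geq3$ for a subgroup
$T\leq\Aut_\F(S)$, with $E=P_1$ and $N_S(E)=P_2$. In the notation of
Proposition~\ref{prop:block}, $V=XY_1C$, the two groups called $Q$ coincide,
and $T$ acts on $E$ as a torus of~$\Lambda$. None of $P_2,\ldots,P_{n-1}$ is
$\F$-radical.
\end{proposition}

\begin{proof}
Let $T$ be a torus of $\Lambda$ which normalizes $N=N_S(E)$. Parametrize it so
that $N/E$ has weight~$2$ and $V/V'$ has weights $\pm1$.
Lemma~\ref{lemma:weights}(2) gives subgroups $X,Y_1\leq V$ of weights $-1$
and~$1$. They generate~$V$, and by~\eqref{eqn:small} the commutator map
$X\times Y_1\to V'$ factors through the field multiplication. So $E$ is a
tower of height~$1$, and by Lemma~\ref{lemma:extend} $N$ is one of height~$2$.

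Given a tower $P\geq N$ of this kind, conjugate it to a fully normalized
position. The image of $E$ is still essential. Suppose that $P\neq S$.
By Lemma~\ref{lemma:step}, $P$ is not $\F$-radical, and every element of $T$
extends to $N_S(P)$. By (F1) and the Schur--Zassenhaus theorem, $T$ lifts to a
subgroup of $\Aut_\F(N_S(P))$. Lemma~\ref{lemma:extend} now makes $N_S(P)$ a
tower. We repeat this until we reach~$S$. As $N\neq S$, we have $n\geq3$.
\end{proof}

\section{The tori}
\label{sect:tori}
\noindent
Fix a complement $H$ to $\Inn(S)$ in $\Aut_\F(S)$. Let $\E$ consist of the
essential subgroups which are normal in~$S$, together with those which are as
in Proposition~\ref{prop:tower} for some $T\leq H$. Then $\E$ is
$H$-invariant. It meets every $\F$-class of essential subgroups, because each
$p'$-subgroup of $\Aut_\F(S)$ is $\Inn(S)$-conjugate into~$H$.
For $D\in\E$ set
\[
T_D=\{\beta\in H \mid D^\beta=D \text{ and } \beta|_D\in L_D\}\,.
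\]
By (F1), restriction embeds $T_D$ in a torus of $L_D/\Inn(D)$ normalizing
$\Out_S(D)$. It is onto this torus, by the extension axiom if $D$ is normal and
by Proposition~\ref{prop:tower} otherwise. So we may regard $T_D$ as a quotient
of the standard torus of~$\Lambda$, and obtain $h_D\colon\f^\times\to T_D$.
All characters of $T_D$ on the composition factors of $S$ are small. This
follows from Lemma~\ref{lemma:modules} if $D$ is normal, and from the shape of
the tower if it is not.

\begin{lemma}
\label{lemma:commute}
The groups $T_D$ with $D\in\E$ commute, and they normalize every member
of~$\E$. If $D\in\E$ is normal in~$S$, then $S/D$ is the largest
$h_D$-invariant quotient of $S$ on which all $h_D$-weights are positive.
\end{lemma}

\begin{proof}
The group $H$ acts faithfully on $S/\Phi(S)$, so it has an abelian normal
subgroup $H_0$ of bounded index. By~\eqref{eqn:small}, distinct small
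characters of $T_D$ remain distinct on $T_D\cap H_0$. So in the action on
$S/\Phi(S)\otimes k$, each $T_D$ lies in the commutative algebra generated
by~$H_0$. Hence the $T_D$ commute.

Suppose that $D$ is normal. The weights on $S/D$ are positive, and by
Lemma~\ref{lemma:modules} those on $D/\Phi(D)[D,S]$ are not. This gives the
last assertion, and shows that $C_H(T_D)$ normalizes~$D$.

If $D$ is not normal, consider its tower. An automorphism which commutes with
$T_D$ preserves $Q=C_S(T_D)$ and $XA=[S,T_D]$. It preserves $X$ by
Lemma~\ref{lemma:weights}(2). It preserves $A$, which is the centralizer of
$(XA)'$ in $XA$, and therefore each~$Y_j$. So it normalizes $D=XY_1Q$.
\end{proof}

\noindent
From now on we assume that $O_p(\F)=1$ and $O^{p'}(\F)=\F$. Let $\F_0$ be the
fusion system generated by $\Inn(S)$ and the $L_D$ with $D\in\E$.

\begin{lemma}
\label{lemma:generate}
\begin{enumerate}
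\item $\F$ is generated by $\F_0$ and~$H$. The only saturated subsystem of
$\F$ containing $\F_0$ is~$\F$.
\item $H$ is generated by elements whose restriction to some $\F$-centric
subgroup lies in~$\F_0$.
\item A normal subgroup $K$ of $S$ which lies in every $D\in\E$ and is
invariant under every $L_D$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement is the Alperin--Goldschmidt theorem \cite[\S I.3]{AKO}.
As $H$ normalizes $\F_0$, it follows that $\F_0$ is the system generated by all
the groups $O^{p'}(\Aut_\F(P))$. The rest of (1) now expresses the hypothesis
$O^{p'}(\F)=\F$, and so does~(2), by \cite[Theorem~I.7.7]{AKO}.
In~(3), the $H$-conjugates of $K$ have the same properties as~$K$. By~(1)
their product is normal in~$\F$.
\end{proof}

\section{The polynomial case}
\label{sect:poly}
\noindent
Suppose that $E\in\E$ is not normal in~$S$. Let $S=XAQ$ be its tower, and write
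\[
T=T_E\,,\qquad S_1=XA=[S,T]\,,\qquad D^*=AQ\,.
\]

\begin{lemma}
\label{lemma:list}
If $D\in\E$ is neither $E$ nor $D^*$, then $S_1\leq D$ and $M_D$
centralizes~$S_1$.
\end{lemma}

\begin{proof}
The group $T$ acts on $U=N_S(D)/D$. It commutes with $T_D$, which is
irreducible on $U/\Phi(U)$. So either $[U,T]=1$ or $[U,T]=U$. Note that
$C\leq Z(S)\leq D$, and that $T$ has no trivial composition factor in $S_1/C$.

If $[U,T]=1$, then $N_{S_1}(D)\leq D$, and so $S_1\leq D$. By
Lemma~\ref{lemma:rank1}(2), $L_D$ normalizes $[D,T]=S_1$. Since $N_Q(D)$ covers
$U$ and centralizes~$S_1$, part~(1) of that lemma shows that $M_D$
centralizes~$S_1$.

If $[U,T]=U$, then $U$ is a section of $S_1/C$. So $N_Q(D)\leq D$, and
$Q\leq D$. If $D\leq D^*$ then $D=D^*$, because $D$ is centric. Otherwise
$X\leq D$ by Lemma~\ref{lemma:weights}(2). Then $D\cap A$ is invariant under
$X$ and~$T$, so $D$ is $XQ$ or one of the~$P_j$. Proposition~\ref{prop:tower}
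excludes $j\geq2$. If $D=XQ$, then $C\neq1$ and $N_S(D)=E\neq S$. The same
proposition, applied to~$D$, now says that $E$ is not radical, which is false.
So $D=E$.
\end{proof}

\noindent
Set $\Theta=TT_{D^*}$ if $D^*$ is essential, and $\Theta=T$ otherwise.
Set $S_2=C_S(\Theta)$.

\begin{lemma}
\label{lemma:split}
We have $S=S_1\times S_2$, and both factors are strongly closed in~$\F_0$.
If $D^*$ is essential, then $A$ is a sum of nontrivial simple modules for
$L_{D^*}$. If $C\neq1$, then $D^*$ is essential and $|C|=q$.
\end{lemma}

\begin{proof}
If $D^*$ is not essential, then every $L_D$ centralizes~$C$, so $C=1$ by
Lemma~\ref{lemma:generate}(3). Thus $S=S_1\times Q$ and $S_2=Q$.

Suppose that $D^*$ is essential, and write $M=M_{D^*}$ and
$\Omega=\Omega_1(Z(D^*))$. As $X$ centralizes $D^*/\Omega$ and $\Phi(D^*)$, so
does~$M$. By Lemma~\ref{lemma:modules},
$\Omega=[\Omega,M]\times C_\Omega(M)$, and both factors are $T$-invariant.
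The first contains $[A,X]$. It also contains~$Y_n$, since $X$ does not
centralize $Y_n$ and the weight $n$ occurs only once. So it contains~$A$.
Its intersection with $Q$ is fixed by~$X$. In a sum of nontrivial simple
modules such fixed points are commutators with~$X$, so this intersection lies
in~$A$. Hence $[\Omega,M]=A$, and $A\cap\Phi(D^*)=1$.

Applying semisimplicity to $D^*/\Phi(D^*)$, we get $D^*=A\times C_{D^*}(M)$.
The second factor is invariant under $X$ and~$\Theta$. It is centralized
by~$X$, by $T$ and by~$T_{D^*}$. If $C\neq1$, then $C=C_A(X)$ is a sum of
highest weight spaces. So $T_{D^*}$ has no nontrivial fixed point on~$C$, and
$|C|=|A:[A,X]|=q$. It follows that $S_2=C_{D^*}(M)$ and $S=S_1\times S_2$.

In both cases $S_1=[S,\Theta]$, and $Q=C\times S_2$. If $D=E$, or if $D=D^*$ is
essential, then $M_D$ normalizes $D\cap S_1$ and centralizes~$S_2$. Any other
$D\in\E$ contains~$S_1$. Then $L_D$ normalizes $[D,\Theta]=S_1$ and
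$C_D(\Theta)=D\cap S_2$, by Lemma~\ref{lemma:rank1}(2).
\end{proof}

\begin{lemma}
\label{lemma:closed}
$H$ normalizes $E$, and $S_1$ and $S_2$ are strongly closed in~$\F$.
\end{lemma}

\begin{proof}
Let $\alpha\in H$ restrict to an $\F_0$-morphism on a centric subgroup.
The same is then true of~$\alpha^{-1}$, so $Z(S_1)^{\alpha^{-1}}\leq S_1$.
Suppose that $E^\alpha\neq E$. By Lemma~\ref{lemma:list}, $S_1$ lies in
$E^\alpha$ and is centralized by $M_{E^\alpha}$. Therefore
$S_1^{\alpha^{-1}}\leq C_E(M_E)=Q$. But $Z(S_1)\leq S_1'$ and $Q'\leq S_2$, a
contradiction. By Lemma~\ref{lemma:generate}(2), $H$ normalizes~$E$. So it
normalizes $T$, $S_1$, $D^*$, $\Theta$ and~$S_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
By \cite[Prop.~3.3]{AOV}, a saturated fusion system with $O^{p'}(\F)=\F$ on a
direct product of strongly closed subgroups is the direct product of its
restrictions to them. So $S_2=1$. Thus $S=XA$ and $\E\subseteq\{E,A\}$.

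If $C=1$, then differentiation identifies $A$ with the polynomials of degree at
most $d=n-1$, and $E$ with~$E_0$. If $C\neq1$, then $A$ is essential, it is the
group of polynomials of degree at most $d=n$, and $E=E_1$. In each case $T$
consists of the automorphisms~$t_a$. By Proposition~\ref{prop:block}, the
groups $\Inn(S)$, $L_E$ and $T$ generate $\mathcal P_0$ or $\mathcal P_1$
respectively.

Suppose that $A$ is essential. Then $L_A$ is a quotient of $\SL_2(q)$, with
$q=p^m$ say. Since $T_A$ commutes with~$T$, it preserves the $T$-eigenlines in
$X\otimes k$ and in $Y_n\otimes k$. The former are therefore spanned by the
positive root vectors $e_1,\ldots,e_m$. From the action of $X$ on polynomials
we see that $e_se_t$ acts as zero for $s\neq t$, and that $e_s$ has a single
nontrivial Jordan block, of size $d+1$. Hence $A\otimes k$ is a sum of simple
modules of dimension $d+1$, one for each factor $\SL_2$, and $Y_n\otimes k$ is
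the sum of their lowest weight spaces. This determines the action of the
negative root subgroup, and the same description applies to binary forms.
So $\Inn(S)$, $L_A$ and $T_A$ generate~$\mathcal G$.

It remains to show that $H=\Theta$. Let $\alpha\in H$ and let $P$ be centric,
with $\alpha|_P$ in~$\F_0$. Write $\alpha|_P$ as a composite of restrictions of
elements of $\Inn(S)$, $L_E$ and~$L_A$. If an element of $L_A$ is used, then
the centric subgroup on which it acts is~$A$. As $|A|>|E|$, we get
$\alpha|_A\in L_A$, that is $\alpha\in T_A$. If only inner automorphisms are
used, then $\alpha=1$ by~(F1).

In the remaining case, note that a centric subgroup of $E$ contains an element
outside~$A$. So any element of $S$ which conjugates it into $E$ lies in
$P_2=N_S(E)$. Hence $\alpha|_P$ is the restriction of an element of $L_E$,
preceded and followed by inner automorphisms of~$S$. Since $\alpha$
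normalizes~$E$, the same observation and (F1) give $\alpha|_E\in L_E$. So
$\alpha\in T$. Now $H=\Theta$ by Lemma~\ref{lemma:generate}(2).
\end{proof}

\section{The Lie type case}
\label{sect:Lie}
\noindent
Now suppose that $\E=\{D_1,\ldots,D_l\}$ consists of normal subgroups of~$S$.
We abbreviate $L_{D_i}$ to $L_i$, and similarly write $T_i$, $h_i$ and
$\Lambda_i$. Let $\TT$ be the abelian group generated by the images of
the~$h_i$.

The composition factors of $S$ under $\TT$ have order~$p$. Each has a
\emph{weight}~$\psi$, which is the linear form on $\bigoplus\mathbb{R}h_i$
whose value $\psi(h_i)$ is its $h_i$-weight. These values are bounded integers.
So a congruence modulo $p-1$ between bounded integer combinations of weights is
an equality. We shall use this without comment.

Since $T_i$ is irreducible on $S/D_i\Phi(S)$ and commutes with~$\TT$, this
group has a single weight~$\alpha_i$. The weights of $S/D_i$ are $\alpha_i$ and
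possibly $2\alpha_i$. We have
\begin{equation}
\label{eqn:Cartan}
\alpha_i(h_j)\leq0<\alpha_i(h_i)\qquad\text{for } i\neq j\,.
\end{equation}
For if $\alpha_i(h_j)>0$, then $D_j\leq D_i$ by Lemma~\ref{lemma:commute}.
Hence $\alpha_i=\alpha_j$, and by symmetry $D_i=D_j$. In particular the
$\alpha_i$ are distinct, and $l\leq r$.

Let $\TT_i\leq\TT$ be generated by the images of the cocharacters
$\alpha_i(h_i)h_j-\alpha_i(h_j)h_i$. It centralizes $S/D_i$, and hence
$L_i/\Inn(D_i)$. Consider an elementary abelian section $W$ of $D_i$ which is
centralized by $D_i$ and invariant under $L_i$ and~$\TT$. By
Lemma~\ref{lemma:modules} it is a direct sum of simple $\Lambda_i$-modules on
which $\TT_i$ acts by scalars. We call these summands \emph{strings}. They are
$\TT$-invariant. The weights of a string have the form $\psi_0+t\alpha_i$,
where $\psi_0(h_i)=0$ and the multiset of values of $t$ is symmetric
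about~$0$. The largest quotient of the string centralized by $S$ carries only
the least value of~$t$.

\begin{lemma}
\label{lemma:lambda}
The $\alpha_i$ are linearly independent. The vector
$\lambda=\sum\lambda_ih_i$ with $\alpha_i(\lambda)=1$ for all $i$ has bounded
nonnegative coefficients.
\end{lemma}

\begin{proof}
Define $B(\mu,\nu)=\sum_\psi\psi(\mu)\psi(\nu)$, summing over all composition
factors of~$S$. Dividing $D_i$ into strings, we find that
\[
\sum_\psi\psi(h_i)>0\qquad\text{and}\qquad B(h_i,-)=b_i\alpha_i\quad
\text{with } b_i>0\,.
\]
By~\eqref{eqn:Cartan}, $B(h_i,h_j)\leq0$ for $i\neq j$. Suppose that
$B(\nu,\nu)=0$, and let $|\nu|$ be obtained by taking absolute values of the
coefficients. Then $B(|\nu|,|\nu|)\leq0$, so every weight vanishes on~$|\nu|$.
Summing over the weights gives $\nu=0$. Thus $B$ is positive definite, and the
$\alpha_i$ are independent.

Write $\lambda=\lambda^+-\lambda^-$ with nonnegative coefficients and disjoint
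supports. Then $0\leq B(\lambda^-,\lambda)\leq-B(\lambda^-,\lambda^-)$, so
$\lambda^-=0$. Finally, the matrix $(\alpha_i(h_j))$ ranges over a finite set
depending only on~$r$.
\end{proof}

\noindent
Call a weight $\psi$ \emph{positive} if $\psi(\lambda)>0$.

\begin{lemma}
\label{lemma:positive}
Every weight of $S$ is positive.
\end{lemma}

\begin{proof}
Let $K$ be the smallest $\TT$-invariant normal subgroup of $S$ such that all
weights of $S/K$ are positive. Fix~$i$, and let $Y$ be the smallest subgroup of
$D_i$, invariant under $L_i$ and~$\TT$, such that all weights of $D_i/Y$ are
positive. Then $K\leq Y$.

By the minimality of~$Y$, every string in $Y/\Phi(Y)[Y,D_i]$ has a weight which
is not positive. So its lowest weight is not positive, and $Y/\Phi(Y)[Y,S]$ has
no positive weight. Hence $Y=K\Phi(Y)[Y,S]$, and $Y=K$. Thus $K$ lies in each
$D_i$ and is invariant under each~$L_i$. By Lemma~\ref{lemma:generate}(3),
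$K=1$.
\end{proof}

\begin{lemma}
\label{lemma:Levi}
The group $U_i=C_S(\TT_i)$ is a complement to $D_i$ in~$S$, and
$C_{L_i}(\TT_i)$ is a complement to $\Inn(D_i)$ in~$L_i$. The $U_i$
generate~$S$. Moreover $S$ has exponent~$p$, and its order is a bounded power
of~$p$.
\end{lemma}

\begin{proof}
If $t\alpha_i$ were a weight of~$D_i$, then so would be $-t\alpha_i$. This
contradicts Lemma~\ref{lemma:positive}. So $C_{D_i}(\TT_i)=1$, and the first
sentence follows by coprime action.

A weight $\psi$ of $S/\Phi(S)$ is positive, so $\psi(h_i)>0$ for some~$i$.
It then does not occur in $D_i\Phi(S)/\Phi(S)$, so $\psi=\alpha_i$. Hence the
$U_i$ generate~$S$. It follows that $\psi(\lambda)=j$ for each weight $\psi$ of
the $j$th lower central factor. As $\psi(\lambda)$ is bounded, so is the class
of~$S$. Being of class less than~$p$ and generated by elements of order~$p$,
the group $S$ has exponent~$p$. Each lower central factor has order at
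most~$p^r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lie}]
By the Lazard correspondence, $S$ is the group of a nilpotent Lie algebra over
$\f$ of bounded dimension. Extend scalars to $k$ to obtain $\mathfrak s$, with
ideals $\mathfrak d_i$ corresponding to the~$D_i$. By Lemma~\ref{lemma:Levi},
$\Lambda_i$ acts on $\mathfrak d_i$ by automorphisms. By
Lemma~\ref{lemma:modules} the Lie algebra $\mathfrak l_i$ of $\bL_i$ acts too.
It acts by derivations, because it is generated by logarithms of unipotent
automorphisms and $p$ is large. The subalgebra of $\mathfrak s$ corresponding to
$U_i$ is identified with the positive part of~$\mathfrak l_i$, compatibly with
the actions on~$\mathfrak d_i$.

Choose Chevalley generators $e_u,f_u$ of~$\mathfrak l_i$, indexed by $u\in I_i$
and permuted by Frobenius. Let $I$ be the disjoint union of the~$I_i$. The
$e_u$ with $u\in I$ generate~$\mathfrak s$.

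Let $u\in I_i$ and $v\in I_j$ with $i\neq j$. Then $e_v\in\mathfrak d_i$. It
spans a $T_j$-eigenspace in the $\alpha_j$-weight space of~$\mathfrak s$, so it
is an eigenvector for~$T_i$. By~\eqref{eqn:small} it is a weight vector
for~$\bL_i$. Write $a_{uv}$ for the value of this weight on the coroot
belonging to~$u$. Since $\alpha_j-\alpha_i$ is not positive, every $f_u$ with
$u\in I_i$ kills~$e_v$. So $e_v$ is a lowest weight vector, and
\[
a_{uv}\leq0\,,\qquad (\ad e_u)^{1-a_{uv}}e_v=0\,,\qquad
a_{uv}=0\iff[e_u,e_v]=0\,.
\]
For $u,v\in I_i$ take $a_{uv}$ from the Cartan matrix of~$\mathfrak l_i$.
Then $(a_{uv})$ is a generalized Cartan matrix, invariant under Frobenius.
For $v\in I_j$ we have
\[
\sum_i\sum_{u\in I_i}\lambda_ia_{uv}=\alpha_j(\lambda)=1\,.
\]
So each component of the matrix has finite type, by \cite[Cor.~4.3]{Kac}.

Let $\mathfrak g=\mathfrak n^-\oplus\mathfrak t\oplus\mathfrak n$ be the
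corresponding semisimple Lie algebra over~$k$, with the $\f$-structure given by
the action of Frobenius on~$I$. Its rank is bounded and $p$ is large. So
$\mathfrak g$ is a direct sum of simple algebras, and $\mathfrak n$ is
presented by the Serre relations. Hence there is a surjection
$\pi\colon\mathfrak n\to\mathfrak s$, defined over~$\f$, which matches the
generators~$e_u$.

Regard $\mathfrak l_i$ as the subalgebra of $\mathfrak g$ attached to~$I_i$,
and let $\mathfrak v_i\subseteq\mathfrak n$ be the nilradical of the
corresponding parabolic subalgebra. Then $\pi(\mathfrak v_i)=\mathfrak d_i$ and
$\ker\pi\subseteq\mathfrak v_i$. The elements of $\mathfrak v_i$ on which $\pi$
commutes with $f_u$ and $[e_u,f_u]$, for all $u\in I_i$, form a subalgebra.
This subalgebra contains the $e_v$ with $v\notin I_i$, and it is stable under
the $e_u$ with $u\in I_i$. So it equals~$\mathfrak v_i$. Thus $\ker\pi$ is
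stable under every $e_u$ and~$f_u$. It is an ideal of $\mathfrak g$ inside
$\mathfrak n$, and so $\pi$ is an isomorphism.

Let $G$ be generated by the automorphisms $\exp\ad x$ of~$\mathfrak g$, for $x$
in $\mathfrak n(\f)$ or $\mathfrak n^-(\f)$. It is a direct product of simple
groups of Lie type in characteristic~$p$, and $\pi$ identifies $S$ with one of
its Sylow subgroups. The $D_i$ become the unipotent radicals of the minimal
parabolic subgroups. By the previous paragraph $L_i=O^{p'}(\Aut_G(D_i))$, and
$T_i$ acts on $S=D_iU_i$ as the torus of the corresponding rank one subgroup.
These tori generate a Cartan subgroup of~$G$. Therefore $\F_S(G)$ is generated
by $\F_0$ and the~$T_i$. By Lemma~\ref{lemma:generate}(1), $\F_S(G)=\F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The subgroup $O_p(O^{p'}(\F))$ is normal in~$\F$, so it is trivial. We may thus
assume that $O^{p'}(\F)=\F$. Both hypotheses pass to direct factors, so by
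induction on $|S|$ we may also assume that $\F$ is not a nontrivial direct
product. Now apply Theorem~\ref{thm:poly} or Theorem~\ref{thm:Lie}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A simple fusion system $\F$ on a nonabelian group satisfies $O_p(\F)=1$ and
$O^{p'}(\F)=\F$, and it is not a nontrivial direct product.
\end{proof}

\section{An example of rank $p-1$}
\label{sect:example}
\noindent
The function $f$ in Theorem~\ref{thm:main} cannot be constant. Let $p\geq5$,
let $\ell$ be a prime with $\ell\equiv1\pmod{p^2}$, and let $\F$ be the fusion
system of $\mathit{PSL}_p(\ell)$ on a Sylow $p$-subgroup~$S$. The diagonal
matrices give an abelian subgroup $A$ of index~$p$, and $S$ has rank $p-1$.

The subgroup $A$ is essential, so it contains $O_p(\F)$. The centre of $S$ has
order~$p$, and is conjugate to the subgroup generated by a cyclic permutation
matrix, which does not lie in~$A$. Hence $O_p(\F)=1$. But $S$ has exponent at
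least~$p^2$, whereas the proofs above show that $S$ has exponent $p$ whenever
Theorem~\ref{thm:main} applies. So $f(p-1)\geq p$.

\begin{rk}
We do not know whether $f$ can be chosen to be linear in the sectional rank.
\end{rk}

\end{document}
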